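# Atoms and molecules are controllable by arbitrarily weak electric fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any atom, ion or molecule, described by its full $N$-body Coulomb Hamiltonian and driven by a homogeneous electric field. We prove that, within each permutation-symmetry sector, every unitary operation on bound states can be approximated with arbitrarily weak smooth fields. No truncation, non-resonance condition or genericity assumption is used. The result cannot extend to all states, even for hydrogen. For a particle in a decaying potential with one positive control potential, we prove that approximate controllability on all of $L^2$, continuum included, holds if and only if the system has no nontrivial invariant subspace.

## 1. Introduction

### 1.1 Known results

Can a laser steer a molecule from any bound state to any other? The main obstacle is the continuous spectrum. A field that drives transitions also ionizes and dissociates, and the recurrence argument that normally reverses the drift fails.

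For drifts with discrete spectrum, approximate controllability is known under non-resonance, coupling or Lie–Galerkin conditions (Chambrion–Mason–Sigalotti–Boscain [2], Nersesyan [3], Boscain–Caponigro–Chambrion–Sigalotti [4], Boscain–Caponigro–Sigalotti [5]). These results cover reduced molecular models such as rigid rotors. With continuous spectrum much less is known; see [9, 10].

* Mirrahimi [1] approximately stabilized a bound state of $-\Delta+V-u(t)\mu$. He assumed dispersive estimates, finitely many bound states, distinct transition frequencies and direct couplings between all of them. He raised the question of controlling states in the continuum.
* Chambrion [6] extended resonant averaging along non-degenerate transitions to mixed spectra, for instance to a Morse oscillator with a truncated dipole.
* Lan, Tarn, Chi and Clark [8] treated hydrogen with a large family of control operators taken from its dynamical algebra.
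* Beauchard and Pozzoli [7] proved small-time approximate controllability on $L^2(\mathbb R^D)$ using $D+1$ controls of unbounded amplitude: the dipole field and an additional Gaussian potential.

To my knowledge, no controllability theorem was known for the many-body Coulomb Hamiltonian with its physical coupling. Nor was global controllability known for a decaying potential with one scalar control.

### 1.2 Results

For a self-adjoint $H$ that is bounded below, put $\Sigma=\inf\sigma_{\rm ess}(H)$. Let $\mathcal H_b=\operatorname{Ran}1_{(-\infty,\Sigma)}(H)$ be the space of bound states.

**Definition.** A control system with drift $H$ and propagator $U_u(t,s)$ is *weak-field controllable on bound states* if the following holds. For all orthonormal families $(\phi_j)_{j\le r}$, $(\phi'_j)_{j\le r}$ in $\mathcal H_b$, all $\delta>0$ and all $k\in\mathbb N$, there are $T>0$, $\theta\in\mathbb R$ and $u\in C_c^\infty((0,T))$ with
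$$\|u\|_{C^k}<\delta,\qquad \|U_u(T,0)\phi_j-e^{i\theta}\phi_j'\|<\delta\quad(j\le r).$$

Take $N\ge2$ particles with masses $m_i>0$ and charges $q_i\ne0$. Assume that both signs of charge occur and that particles of equal mass have equal charge, as for electrons and nuclei. In a homogeneous field $\mathbf E(t)\in\mathbb R^3$ the centre of mass separates. The internal motion takes place on
$$\mathcal X=\Big\{x\in(\mathbb R^3)^N:\sum m_ix_i=0\Big\},\qquad \langle x,x'\rangle=\sum 2m_i\,x_i\cdot x_i',$$
and obeys
$$i\partial_t\psi=\Big(H-\mathbf E(t)\cdot\sum_i q_ix_i\Big)\psi,\qquad H=-\Delta+\mathcal V,\qquad \mathcal V=\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|}.\tag{1}$$
The group $\Gamma$ of permutations of identical particles commutes with (1). We must therefore work in a sector
$$\mathcal H_\tau=\{\psi\in L^2(\mathcal X;V_\tau):\psi(\sigma x)=\tau(\sigma)\psi(x)\text{ for }\sigma\in\Gamma\},$$
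where $(\tau,V_\tau)$ is an irreducible unitary representation of $\Gamma$. For helium the two sectors are para- and orthohelium.

**Theorem 1.** *For every such system and every sector $\mathcal H_\tau$, equation (1) with control $\mathbf E$ is weak-field controllable on bound states. The field can be chosen with $\int\mathbf E\,dt=0$.*

The nuclei are dynamical, so the theorem covers electronic, vibrational and rotational states together. It allows degenerate levels, infinitely many levels and embedded eigenvalues. It does not extend to arbitrary states.

**Proposition 2.** *Let $N=2$. For every unit vector $\phi$ and every $\delta>0$ there is a unit initial state such that $|\langle\phi,\psi(T)\rangle|<\delta$ for all $T\ge0$ and all smooth fields, however strong.*

We next return to the setting of [1]. Say that a bounded function $\mu$ *vanishes at infinity* if $\{|\mu|>\epsilon\}$ has finite measure for every $\epsilon>0$. Consider
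$$i\partial_t\psi=(H-u(t)\mu)\psi,\qquad H=-\Delta+V\ \text{ on }L^2(\mathbb R^D),\tag{2}$$
with $\mu$ real, bounded and vanishing at infinity. Let $V$ either be of the same type or satisfy assumption (A) of [1]. From (A) we use only that $H$ is bounded below with form domain $W^{1,2}$, that $\sigma_{\rm ess}(H)=[0,\infty)$, and that for $t\neq0$ the operator $e^{-itH}$ is bounded from $L^1$ to $L^\infty$ up to a finite-rank term. Call (2) *irreducible* if no nontrivial closed subspace is invariant under $\mu$ and all $e^{itH}$.

**Theorem 3.** *(i) If (2) is irreducible, it is weak-field controllable on bound states.*

*(ii) Suppose $\mu>0$ almost everywhere, and allow smooth controls of any amplitude. Then (2) is approximately controllable, up to phase, on the whole unit sphere of $L^2$ if and only if it is irreducible. In that case the propagators, times phases, are strongly dense in the unitary group.*

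Section 7 gives explicit irreducible examples. Theorems 1 and 3 follow from a general principle: *if a system is controllable when time may run backwards, then its bound states are controllable in forward time with weak controls.*

Let $H\ge1$ be self-adjoint on a separable Hilbert space $\mathcal H$, with $\sigma_{\rm ess}(H)=[\Sigma,\infty)$. (Adding a constant to $H$ changes only phases.) Let $B=(B_1,\dots,B_d)$ be symmetric operators on $D(H^{1/2})$ with $B_jH^{-1/2}$ bounded. Let $\mathscr S$ be the Schwartz space of functions $\mathbb R\to\mathbb R^d$. Let $\mathscr S_\beta$ consist of those $f$ for which $\hat f(\omega)=\int f(t)e^{i\omega t}dt$ is supported in $[-\beta,\beta]$; such $f$ are called *band-limited*. Put
$$B(f)=\int e^{itH}\,(f(t)\cdot B)\,e^{-itH}\,dt .$$

**Theorem 4.** *Assume that*

*(a) for some band-limited $f$, the operator $B(f)$ is bounded and is not a scalar;*

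*(b) the operators $e^{it(H+c\cdot B)}$, with $t\in\mathbb R$ and $c\in\mathbb R^d$, generate a strongly dense subgroup of $U(\mathcal H)$.*

*Then $i\dot\psi=(H+u(t)\cdot B)\psi$ is weak-field controllable on bound states.*

The proofs use compactness and give no bound on the control time.

### 1.3 Method and credits

A slowly varying pulse does not ionize, up to any prescribed order of perturbation theory. By causality, slow pulses and one weak probe nevertheless detect the whole dynamical Lie algebra (Section 3). The continuum is then used as a filter, which turns these high-order effects into lossless operations (Section 4).

Several ideas are borrowed. Idempotents of weakly closed semigroups come from Jacobs, de Leeuw and Glicksberg [13]. The filter is a form of the quantum Zeno effect [14]. Linearizing around a nontrivial loop is the idea of Coron's return method [15]. Alternating retarded and advanced solutions are a device of causal perturbation theory [16]. Lemma 14 is the saturation step of Duca and Nersesyan [17]. Deepening the well to capture the continuum was suggested in [1].

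Inner products are antilinear in the first variable. We use two standard facts [11, Ch. VIII].

* **Trotter's formula** holds when the sum of two self-adjoint operators is essentially self-adjoint on the intersection of their domains.
* **The core criterion:** if self-adjoint operators satisfy $A_l\phi\to A\phi$ on a core of $A$, then $h(A_l)\to h(A)$ strongly for every bounded continuous $h$.

## 2. Scattering operators

Sections 2–4 work under the hypotheses of Theorem 4. Let $\mathcal D$ be the space of vectors with compact spectral support for $H$. Let $\mathcal D^\infty=\bigcap_nD(H^n)$, with its Fréchet topology.

For $u\in\mathscr S$, the operator $H+u(t)\cdot B$ is self-adjoint on $D(H)$, and Kato's theorem gives a unitary propagator preserving $D(H)$. Along solutions in $D(H)$,
$$\tfrac d{dt}\langle\psi,(H+u\cdot B)\psi\rangle=\langle\psi,u'\cdot B\psi\rangle .$$
By Gronwall's lemma, $\|H^{1/2}\psi(t)\|$ is bounded on $\mathbb R$. Hence $e^{itH}U_u(t,0)$ and its inverse have integrable derivatives on $D(H)$, and both converge strongly as $t\to\pm\infty$. Therefore
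$$S(u)=\operatorname*{s-lim}_{t\to+\infty,\ s\to-\infty}e^{itH}U_u(t,s)e^{-isH}$$
exists and is unitary.

**Lemma 5.** *There are continuous multilinear maps $S_n:\mathscr S_{\mathbb C}^n\times\mathcal D^\infty\to\mathcal D^\infty$, with $S_0=1$ and $S_1(f)=-iB(f)$, having the following properties.*

*(i) For $\phi\in\mathcal D^\infty$ and every $M$, uniformly for $u$ in bounded subsets of $\mathscr S$,*
$$S(\varepsilon u)\phi=\sum_{n\le M}\varepsilon^nS_n(u,\dots,u)\phi+O(\varepsilon^{M+1}).$$

*(ii) Let $I,J_1,\dots,J_n$ be compact intervals. If $\phi$ has spectral support in $I$ and $\operatorname{supp}\hat f_i\subset J_i$, then $S_n(f_1,\dots,f_n)\phi$ has spectral support in $I+J_1+\dots+J_n$.*

*Proof.* Let $\mathcal E$ be the space of smooth $\psi:\mathbb R\to D(H)$ that are bounded in graph norm together with all derivatives. For $\psi\in\mathcal E$, the function $g=f\cdot B\psi$ is an $\mathcal H$-valued Schwartz function. Put
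$$(I_f\psi)(t)=-i\int_0^\infty e^{-isH}g(t-s)\,ds .$$
All derivatives of $I_f\psi$ are bounded in $\mathcal H$, and $HI_f\psi=i\partial_tI_f\psi-g$. So $I_f\psi\in\mathcal E$, with continuous dependence on $(f,\psi)$. Moreover,
$$\lim_{t\to+\infty}e^{itH}I_f\psi(t)=-i\int e^{isH}g(s)\,ds,$$
and this vector lies in $\mathcal D^\infty$ by repeated integration by parts. With $\psi_0(t)=e^{-itH}\phi$, define
$$S_n(f_1,\dots,f_n)\phi=\lim_{t\to+\infty}e^{itH}(I_{f_n}\cdots I_{f_1}\psi_0)(t).$$

The sum $\sum_{n\le M}\varepsilon^nI_u^n\psi_0$ is asymptotic to $\psi_0$ at $-\infty$. It solves the equation with control $\varepsilon u$ up to an error of size $O(\varepsilon^{M+1})$ in $L^1(\mathbb R;\mathcal H)$. Duhamel's formula and unitarity give (i).

For (ii), time translation gives
$$e^{itH}S_n(f_1,\dots,f_n)\phi=S_n(f_1(\cdot-t),\dots,f_n(\cdot-t))\,e^{itH}\phi .$$
Write $I+\sum J_i=[c-h,c+h]$. After multiplication by $e^{-itc}$, the right side is entire in $t$ and bounded by $C(1+|t|)^Ce^{h|\operatorname{Im}t|}$. The Paley–Wiener theorem gives (ii). ∎

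The operators $S(u)$ are unitary and their Taylor coefficients preserve $\mathcal D^\infty$. So any product of operators $S(\sum_i\varepsilon_iu_i)^{\pm1}$ has an asymptotic expansion on $\mathcal D^\infty$, obtained by formally inverting and multiplying the series. Its coefficients obey the same energy rule (ii).

**Lemma 6.** *For band-limited $f$, the operator $B(f)$ preserves $\mathcal D$ and is essentially self-adjoint there. For band-limited $f_1,\dots,f_r$ and $\phi\in\mathcal D$, the vector $e^{-is_rB(f_r)}\cdots e^{-is_1B(f_1)}\phi$ is the sum of its power series for all $s\in\mathbb R^r$. The operators $e^{itH}$ and $e^{iB(f)}$ generate a dense subgroup of $U(\mathcal H)$.*

*Proof.* Each $B(f_i)$ is $H^{1/2}$-bounded and raises energy by a bounded amount. Hence a product of $n$ of them, applied to $\phi$, has norm at most $C^{n+1}\sqrt{n!}$. This gives the first two claims, using Nelson's analytic vector theorem.

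By Trotter's formula, the closed group in question contains $e^{it(H+B(f))}$. Let $f$ tend to $c\,\delta_0$ along a band-limited approximate identity. The core criterion gives $e^{it(H+c\cdot B)}$, and (b) applies. ∎

## 3. Slow pulses detect every direction

Call $\ell$ a *test functional* if $\ell(A)=\sum_a\langle\phi_a',A\phi_a\rangle$ for finitely many $\phi_a,\phi_a'\in\mathcal D$ with $X=\sum_a|\phi_a\rangle\langle\phi'_a|\neq0$.

**Lemma 7.** *For each test functional $\ell$ there are $n\ge0$ and band-limited $f_0,\dots,f_n$ with*
$$\ell\big([B(f_1),[B(f_2),\dots,[B(f_n),B(f_0)]\dots]]\big)\ne0 .\tag{3}$$

*Proof.* Suppose not. Let $A=B(f_0)$ be as in (a), and let $g$ be a product of exponentials as in Lemma 6. The Taylor coefficients in $s$ of $\ell(g^*Ag)$ are multiples of expressions (3), so $\ell(g^*Ag)=0$.

Conjugation by $e^{itH}$ only translates the functions $f_i$. Hence $\ell(U^*AU)=0$ for all $U$ in the dense group of Lemma 6. By continuity, $\operatorname{Tr}(AUXU^*)=0$ for every unitary $U$.

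On every sufficiently large finite-dimensional subspace, $X$ is not scalar. Its unitary conjugates there span a space containing all traceless operators. So all finite-dimensional compressions of $A$ are scalar, which contradicts (a). ∎

For $u_1,\dots,u_{2n},v\in\mathscr S$, with $u_0=0$, define
$$Z=S(u_{2n})^{-1}S(u_{2n-1})\cdots S(u_2)^{-1}S(u_1),$$
$$R(u_1,\dots,u_{2n};v)=Z^{-1}S(u_{2n})^{-1}S(u_{2n}+v)\,Z .$$
Note that $R=1$ when $v=0$. Let $R_n$ be the coefficient of $\varepsilon^n\eta$ in $R(\varepsilon u_1,\dots,\varepsilon u_{2n};\eta v)$. It is linear in $v$.

**Proposition 8.** *For each test functional $\ell$ there is $n$ with the following property. For every $\beta>0$ there are $u_1,\dots,u_{2n}\in\mathscr S_\beta$ and $v\in\mathscr S$ with $\ell(R_n)\ne0$.*

The essential point is that $n$ does not depend on $\beta$.

*Proof.* We use the increments $v_k=u_k-u_{k-1}$ as variables, and set $v_{2n+1}=v$ and $u_{2n+1}=u_{2n}+v$.

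*Causality.* Let $1\le k\le 2n$, and suppose $v_{k+1},\dots,v_{2n+1}$ are supported in $[-T,T]$. Let $J=(T,\infty)$ for odd $k$ and $J=(-\infty,-T)$ for even $k$. We claim that $R$ does not change when $v_k$ is modified on $J$.

Given $\phi$, let $\psi^0(t)=e^{-itH}\phi$. Let $\psi^l$ be the solution with control $u_l$ that is asymptotic to $\psi^{l-1}$ at $-\infty$ if $l$ is odd, and at $+\infty$ if $l$ is even. Define $\psi'^l$ from $\phi'$ in the same way. The incoming datum of both $\psi^{2n}$ and $\psi^{2n+1}$ is $Z\phi$, so
$$\langle\phi',R\phi\rangle=\lim_{t\to+\infty}\langle\psi'^{2n}(t),\psi^{2n+1}(t)\rangle=\langle\psi'^{2n}(T),\psi^{2n+1}(T)\rangle .$$
For $l>k$, the solutions $\psi^l$ and $\psi^{l-1}$ agree at $-T$ or at $T$. The right side is therefore determined by $\psi^k$, $\psi'^k$ and the controls, all restricted to $[-T,T]$. None of these restrictions depends on $v_k|_J$. This proves the claim.

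*Density.* For every open half-line $J$, the space $\mathscr S_\beta+C_c^\infty(J)$ is dense in $\mathscr S$. Indeed, a tempered distribution annihilating it is supported in a half-line. Its Fourier transform is then the boundary value of a function holomorphic in a half-plane. That boundary value vanishes on $(-\beta,\beta)$, so it is zero.

*Conclusion.* Take $n$ and $f_0,\dots,f_n$ from Lemma 7. The function $\Phi(v_1,\dots,v_{2n+1})=\ell(R_n)$ is continuous on $\mathscr S^{2n+1}$. Suppose the proposition fails for this $n$ and some $\beta$. Then the following statement holds for $k=2n$:

$(\ast_k)$ $\quad\Phi=0$ whenever $v_1,\dots,v_k\in\mathscr S_\beta$ and $v_{k+1},\dots,v_{2n+1}\in C_c^\infty$.

By causality and density, $(\ast_k)$ extends to all $v_k\in\mathscr S$, so it implies $(\ast_{k-1})$. From $(\ast_0)$ and continuity we get $\Phi\equiv0$.

Now choose $u_{2k}=0$, $u_{2k-1}=s_kf_k$ and $v=f_0$. The coefficient of $s_1\cdots s_n$ in $\Phi$ is $-i^{n+1}$ times the left side of (3). This is a contradiction. ∎

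## 4. Proof of Theorem 4

Fix $\delta$ and $k$, and use the norm $\|u\|_{C^k}=\max_{j\le k}\|u^{(j)}\|_\infty$. Let $\mathcal W$ be the closure, in the **weak** operator topology, of
$$\{e^{i\theta}U_u(T,0):\ \theta\in\mathbb R,\ T>0,\ u\in C_c^\infty((0,T)),\ \|u\|_{C^k}<\delta\}.$$
Multiplication is separately weakly continuous, so $\mathcal W$ is a compact metrizable semigroup of contractions. We often use the following fact: if contractions $L_l$ tend weakly to $L$ and $\|L\chi\|=\|\chi\|$, then $L_l\chi\to L\chi$ in norm.

Fix $\Lambda<\Sigma$ such that the finite-rank projection $F=1_{(-\infty,\Lambda]}(H)$ is nonzero. By the fact just stated, it suffices to show that every unitary of $F\mathcal H$ is the restriction of an element of $\mathcal W$.

### Step 1. The smallest filter

Let $P$ project onto the closed span of all eigenvectors of $H$. There are $t_l\to+\infty$ with $e^{-it_lH}\to P$ weakly. Indeed, the approximate return times of finitely many eigenvectors form a set of positive lower density. By Wiener's theorem, matrix coefficients on $\ker P$ tend to zero outside a set of density zero. A diagonal choice gives the sequence $t_l$.

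Taking limits of $e^{-i(t_l-t)H}$ gives $e^{itH}P\in\mathcal W$ for all real $t$. Consequently,
$$PS(u)P\in\mathcal W\qquad\text{for } u\in\mathscr S,\ \|u\|_{C^k}<\delta .\tag{4}$$
For $u$ supported in $(-T,T)$, this follows from $S(u)=e^{iTH}U_u(T,-T)e^{iTH}$. For general $u$, cut it off smoothly beyond $|t|=T$. On vectors of $\mathcal D$ this changes the wave operators $\lim_{t\to\pm\infty}U_u(0,t)e^{-itH}$ by $O(\int_{|t|>T}|u|)$. So the scattering operators converge weakly, which proves (4).

Suppose $P=1$. Then $\mathcal W$ contains all $e^{itH}$. It also contains $e^{-iB(f)}=\text{s-}\lim_l S(f/l)^l$ for band-limited $f$, by Chernoff's product formula [20]. Lemma 6 finishes the proof in this case. **From now on $P\ne1$.**

Consider the orthogonal projections in $\mathcal W$ that dominate $F$. This family contains $P$. It is closed under intersections, because $(Q_1Q_2)^l\to Q_1\wedge Q_2$, and under decreasing limits. So it has a smallest element $Q$, and $F\le Q\le P$. The projections $(e^{itH}P)Q(e^{-itH}P)$ belong to the family for all real $t$, so $Q$ commutes with $H$.

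Let $K$ be the set of $L\in Q\mathcal WQ$ that restrict to a unitary of $F\mathcal H$.

**Lemma 9.** *$K$ is a group of unitaries of $Q\mathcal H$.*

*Proof.* Let $L\in K$. The weak limit points of $(L^l)$ form a compact semigroup with separately continuous product. By the Ellis–Numakura lemma it contains an idempotent. A contractive idempotent is an orthogonal projection, and this one lies between $F$ and $Q$. So it equals $Q$.

If $L^{l_j}\to Q$, then any limit point of $L^{l_j-1}$ is an inverse of $L$ in $K$. A contraction with a contractive inverse is unitary. ∎

The next lemma says that a pulse which hardly damages $F\mathcal H$ cannot leak out of $Q\mathcal H$.

**Lemma 10.** *Let $U_\varepsilon$ be unitaries with $QU_\varepsilon Q\in\mathcal W$. Let $a>0$, and let $\zeta\in\ker Q$ be a unit vector. Suppose that, as $\varepsilon\downarrow0$,*
$$\|(1-F)U_\varepsilon F\|=o(\varepsilon^{2a}),\qquad \varepsilon^{-a}QU_\varepsilon^*\zeta\to\chi .$$
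*Then $\chi=0$.*

*Proof.* Put $L=QU_\varepsilon Q$ and $M=\lceil\varepsilon^{-2a}\rceil$. On $F\mathcal H$, the operator $L$ is within $o(\varepsilon^{2a})$ of a unitary of $F\mathcal H$. Let $\Pi$ be any product of elements of $K$ and at most $M$ factors $L$. On $F\mathcal H$, it is within $o(1)$ of such a unitary, uniformly in $\Pi$.

Every weak limit of such products as $\varepsilon\to0$ therefore lies in $K$, and is isometric on $\chi$ by Lemma 9. By compactness, $\sup_\Pi\operatorname{dist}(\Pi\chi,K\chi)\to0$.

Since $K$ is a group, we can choose $g_l\in K$ recursively so that the vectors $\chi_0=\chi$, $\chi_{l+1}=g_lL\chi_l$ satisfy $\max_{l\le M}\|\chi_l-\chi\|=o(1)$. Then, uniformly for $l<M$,
$$\|\chi_l\|^2-\|\chi_{l+1}\|^2=\|(1-Q)U_\varepsilon\chi_l\|^2\ge|\langle QU_\varepsilon^*\zeta,\chi_l\rangle|^2=\varepsilon^{2a}\big(\|\chi\|^4+o(1)\big).$$
Summing over $l<M$ gives $\|\chi\|^4\le o(1)$. ∎

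### Step 2. The filter has finite rank

Let $4\omega>0$ be the distance between the spectra of $H$ on $F\mathcal H$ and on $\ker F$. Given $n$, set $b=2n+1$ and $\beta=\omega/(4b)$. For $w\in\mathscr S_\beta$ and $v\in\mathscr S_\omega$, let
$$U_\varepsilon=S(\varepsilon w+\varepsilon^bv).$$
By (4), $QU_\varepsilon Q\in\mathcal W$ for small $\varepsilon$. A term of order less than $3b$ in $\varepsilon$ contains $v$ at most twice. By Lemma 5(ii), it shifts energy by at most $3b\beta+2\omega<4\omega$. Hence $\|(1-F)U_\varepsilon F\|=O(\varepsilon^{3b})$.

Let $\zeta\in\mathcal D\cap\ker Q$. By Lemma 10, the first nonzero term in the expansion of $QU_\varepsilon^*\zeta$, if there is one, has order at least $3b/2>b+n$.

Apply this first with $v=0$ and then with general $v$. It follows that the coefficients of $\varepsilon^i\eta^j$ in $S(\varepsilon w+\eta v)^{-1}$, for $i\le n$ and $j\le1$, preserve $\mathcal D\cap\ker Q$. By formal inversion, the same holds for $S(\varepsilon w+\eta v)$. Therefore
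$$\langle\chi,R_n\zeta\rangle=0\qquad(\chi\in Q\mathcal D,\ \ \zeta\in\mathcal D\cap\ker Q,\ \ u_1,\dots,u_{2n}\in\mathscr S_\beta,\ \ v\in\mathscr S_\omega).\tag{5}$$

Now suppose $\chi$ and $\zeta$ have spectral support in one interval $I$ of length at most $\omega/4$. Since $n\beta\le\omega/8$, Lemma 5(ii) shows that $\langle\chi,R_n\zeta\rangle$ depends only on the restriction of $\hat v$ to $[-\omega/2,\omega/2]$. So (5) holds for all $v\in\mathscr S$. As $n$ was arbitrary, Proposition 8 forces $\chi=0$ or $\zeta=0$.

Thus $Q1_I(H)$ is $0$ or $1_I(H)$ for every such $I$. In other words, $Q=q(H)$ for a locally constant function $q:\sigma(H)\to\{0,1\}$. The function $q$ is constant on $[\Sigma,\infty)$, and the value $1$ there would give $P=1$. So $q$ vanishes near $[\Sigma,\infty)$. We conclude that **$Q$ is the spectral projection of finitely many isolated eigenvalues of finite multiplicity.**

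### Step 3. All unitaries of $Q\mathcal H$ occur

Regard $Q\mathcal WQ\subset\mathcal W$ as a compact semigroup of matrices on $E=Q\mathcal H$. Its unitary elements form a closed subsemigroup of $U(E)$, hence a compact Lie group $G$. Let $\mathfrak g$ be its Lie algebra.

**Lemma 11.** *There is $C$ such that $\operatorname{dist}(L,G)\le C\operatorname{dist}(L,U(E))$ for all $L\in Q\mathcal WQ$.*

*Proof.* Use the Hilbert–Schmidt norm. If the lemma fails, there are $L_l$ with $d_l=\operatorname{dist}(L_l,G)>0$ and $\operatorname{dist}(L_l,U(E))=o(d_l)$. All limit points of $L_l$ are unitary, hence in $G$, so $d_l\to0$.

After multiplying by elements of $G$, we may assume that $1$ is a nearest point of $G$ to $L_l$. Along a subsequence, $(L_l-1)/d_l\to Y$, where $\|Y\|=1$ and $Y$ is real-orthogonal to $\mathfrak g$. Since $L_l^*L_l=1+o(d_l)$, the matrix $Y$ is skew-adjoint. But $L_l^{\lfloor t/d_l\rfloor}\to e^{tY}$ for $t>0$, so $e^{tY}\in G$. Hence $Y\in\mathfrak g$, a contradiction. ∎

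Given $n$, choose $\beta$ so that $n\beta$ is smaller than the distance between the spectra of $H$ on $E$ and on $E^\perp$. Take $u_1,\dots,u_{2n}\in\mathscr S_\beta$ and $v\in\mathscr S$. Put
$$\eta=\varepsilon^{n+1},\qquad R=R(\varepsilon u_1,\dots,\varepsilon u_{2n};\eta v).$$

By Lemma 5, each scattering operator $S$ occurring in $R$ satisfies $\|(1-Q)S^{\pm1}Q\|=O(\eta)$. So $QSQ$ is within $O(\eta^2)$ of $U(E)$. By (4) and Lemma 11, it is within $O(\eta^2)$ of $G$. The same holds for its adjoint $QS^{-1}Q$.

Inserting $Q$ between the factors of $QRQ$ costs $O(\eta^2)$. Hence $\operatorname{dist}(QRQ,G)=O(\eta^2)$. On the other hand, since $R=1$ when $v=0$,
$$QRQ=1+\eta\sum_{i\le n}\varepsilon^iY_i+O(\eta^2),\qquad Y_n=QR_nQ .$$
Elements of $G$ within $O(\eta)$ of $1$ lie in $1+\mathfrak g+O(\eta^2)$. So $\sum_{i\le n}\varepsilon^iY_i\in\mathfrak g+O(\varepsilon^{n+1})$, which gives $QR_nQ\in\mathfrak g$.

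If $\mathfrak g\ne\mathfrak u(E)$, choose a nonzero $X\in\mathfrak u(E)$ orthogonal to $\mathfrak g$. The test functional $\ell(A)=\operatorname{Tr}(XQAQ)$ then contradicts Proposition 8. So $G=U(E)$. Since $E\supset F\mathcal H$, Theorem 4 follows. ∎

## 5. Tools for verifying hypothesis (b)

We use the classification of irreducible finitary Lie algebras, due to Baranov and Baranov–Strade [12]:

> Let $\mathfrak l$ be a complex Lie algebra of finite-rank operators acting irreducibly on an infinite-dimensional complex vector space $W$. Then one of the following holds. Either there is a subspace $\Pi$ of the algebraic dual of $W$ such that $\mathfrak l\subset W\otimes\Pi$ and $\mathfrak l$ contains all traceless elements of $W\otimes\Pi$; or $\mathfrak l$ preserves a nondegenerate symmetric or alternating bilinear form on $W$.

**Proposition 12.** *Let $H$ be self-adjoint, bounded below and unbounded above. Let $\mathcal A$ be a set of bounded self-adjoint operators such that $\int_0^se^{itH}Ae^{-itH}dt$ is compact for all $A\in\mathcal A$ and $s>0$. If $\{e^{itH}\}\cup\mathcal A$ is irreducible, then the strongly closed group $\mathcal G$ generated by all $e^{itH}$ and $e^{itA}$ is $U(\mathcal H)$.*

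*Proof.* Let $\mathfrak c$ be the set of compact skew-adjoint $C$ with $e^{tC}\in\mathcal G$ for all $t$. By the Lie product and commutator formulas, it is a norm-closed real Lie algebra. It is invariant under conjugation by $\mathcal G$. Approximation by Riemann sums shows that it contains $i\int_0^se^{itH}Ae^{-itH}dt$. In particular $\mathcal A\subset\mathfrak c''$ and $\mathfrak c\ne0$.

*Commutants.* Let $\mathfrak a\subset\mathfrak c$ be a nonzero $\mathcal G$-invariant subspace. Its common kernel is $\mathcal G$-invariant, hence zero. The structure theorem for $C^*$-algebras of compact operators [19, §1.4] gives
$$\mathcal H=\bigoplus_j\mathcal H_j\otimes\mathbb C^{n_j},\qquad \mathfrak a'=\prod_j1\otimes M_{n_j}(\mathbb C),\qquad n_j<\infty .$$
The group $\mathcal G$ permutes the summands, and by continuity its one-parameter subgroups fix each of them. So there is only one summand. Thus $\mathfrak a'\cong M_n(\mathbb C)$, and $\mathfrak a'$ contains no nonzero compact operator.

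Take $\mathfrak a=\mathfrak c$. Conjugation by $e^{itH}$ is a continuous one-parameter group of automorphisms of $M_n(\mathbb C)$, so it fixes a minimal projection. That projection commutes with $e^{itH}$ and $\mathcal A$, so it equals $1$. Hence $\mathfrak c'=\mathbb C$.

*Finite-rank elements.* In particular, there are non-commuting $iK,C\in\mathfrak c$. Let $P_\lambda$ be the eigenprojections of $K$. For some $\omega\ne0$, the norm limit
$$\lim_{T\to\infty}\frac2T\int_0^T\cos(\omega t)\,e^{itK}Ce^{-itK}dt=\sum_{\lambda-\lambda'=\pm\omega}P_\lambda CP_{\lambda'}$$
is nonzero. It has finite rank, because $K$ is compact and $\max(|\lambda|,|\lambda'|)\ge|\omega|/2$ in each term. So the Lie algebra $\mathfrak f$ of finite-rank elements of $\mathfrak c$ is nonzero.

For $M\in\mathfrak f'$ and $C\in\mathfrak c$ we have $e^{tC}Me^{-tC}\in\mathfrak f'$. So $[C,M]$ is a compact element of $\mathfrak f'$, hence zero. Thus $\mathfrak f'=\mathbb C$.

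Let $W$ be the span of the ranges of the elements of $\mathfrak f$; it is dense. Let $\mathcal R$ be the complex associative algebra generated by $\mathfrak f$; it is weakly dense in $B(\mathcal H)$. If $E$ is the sum of the ranges of $C_1,\dots,C_r\in\mathfrak f$, its projection $e$ is a polynomial without constant term in $\sum C_j^*C_j$. So $e\in\mathcal R$ and $e\mathcal Re=\operatorname{End}(E)$. It follows that $\mathcal R$ is spanned by the $|w\rangle\langle w'|$ with $w,w'\in W$. Hence $\mathfrak f_{\mathbb C}$ acts irreducibly on $W$, and the classification applies.

*First case.* Here $\mathcal R\subset W\otimes\Pi$, so $\mathfrak f\supset\mathfrak{su}(E)$ for every finite-dimensional $E\subset W$. The union of the groups $SU(E)$ is strongly dense in $U(\mathcal H)$, and we are done.

*Second case.* Let $\Phi$ be the invariant form. The identity $\Phi(Cw',w)=-\Phi(w',Cw)$, for $C\in\mathfrak f$, shows that $\Phi(w',w)=\langle Jw',w\rangle$ for an injective antilinear $J:W\to W$ commuting with $\mathfrak f$. The map $J^2$ commutes with $\mathcal R$, so it is scalar. Also $\|Jw\|^2=\pm\langle J^2w,w\rangle$. After normalization, $J$ therefore extends to an antiunitary.

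The unitary $e^{itH}Je^{-itH}J^{-1}$ commutes with $\mathfrak f$, so it is scalar. Therefore $JHJ^{-1}=c-H$ for a real constant $c$. This is impossible, because $H$ is bounded below but not above. ∎

The next three lemmas concern $H=-\Delta+V$ on $L^2(\mathbb R^D)$.

**Lemma 13.** *Let $\mu$ be real, bounded and vanishing at infinity. Then $\int_0^se^{itH}\mu e^{-itH}dt$ is compact in each of these cases:*

*(i) for $t\ne0$, the operator $e^{-itH}$ is bounded $L^1\to L^\infty$ up to a finite-rank term;*

*(ii) $\Theta(t)=e^{-it\Delta}e^{-itH}$ is norm continuous.*

*Proof.* By linearity and uniform approximation, assume $\mu=\nu^2$ with $\nu\in L^2\cap L^\infty$. The integral equals $J^*J$, where $J\psi=\nu e^{-itH}\psi\in L^2([0,s];L^2)$.

In case (i), $JJ^*$ is an integral operator in time with kernel $\nu e^{-i(t-t')H}\nu$. This kernel is uniformly bounded, and is Hilbert–Schmidt for $t\ne t'$. Approximating it in $L^2([0,s]^2)$ by step functions with compact values shows that $JJ^*$ is compact. This covers $H=-\Delta$.

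In case (ii), write $J\psi=\nu e^{it\Delta}\Theta(t)\psi$ and approximate $\Theta$ uniformly by step functions. ∎

In the next two lemmas, $D(H)=W^{2,2}$.

**Lemma 14.** *Let $\mathcal G$ be a strongly closed unitary group containing all $e^{itH}$. Let $\mathcal F$ be the set of real measurable $F$ with $e^{itF}\in\mathcal G$ for all $t$. Then $\mathcal F$ is a vector space closed under almost everywhere limits. If $F,G\in\mathcal F$ are smooth, then $\nabla F\cdot\nabla G\in\mathcal F$.*

*Proof.* The first claim follows from dominated convergence. On $C_c^\infty$ we have $s^{-2}e^{isF}He^{-isF}\to|\nabla F|^2$ as $s\to\infty$. Apply the core criterion and polarize. ∎

**Lemma 15.** *Let $\Gamma_0$ be a finite group of linear maps of $\mathbb R^D$, and let $\Omega$ be the set of points with trivial stabilizer. Suppose a bounded operator $M$ commutes with all $e^{itH}$ and all bounded $\Gamma_0$-invariant functions. Then*
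$$M\psi=\sum_{\gamma\in\Gamma_0}m_\gamma\cdot(\psi\circ\gamma).$$
*On each component of $\Omega$, the function $m_\gamma$ is constant. It vanishes there unless $\gamma$ is orthogonal and $V\circ\gamma=V$ on that component.*

*Proof.* Over a fundamental domain, $M$ is a decomposable operator with fibre $\mathbb C^{\Gamma_0}$. This gives the formula with $m_\gamma\in L^\infty$.

Let $O\subset\Omega$ be a ball whose images under $\Gamma_0$ are disjoint, and let $\varphi\in C_c^\infty(O)$. The operator $M$ preserves $W^{2,2}$. Apply $HM=MH$ to $\varphi\circ\gamma^{-1}$ and restrict to $O$. We obtain $m_\gamma\in W^{2,2}_{\rm loc}(O)$ and
$$-\Delta(m_\gamma\varphi)+Vm_\gamma\varphi=-m_\gamma\,(\Delta(\varphi\circ\gamma^{-1}))\circ\gamma+m_\gamma(V\circ\gamma)\varphi .$$
Now compare the coefficients of the derivatives of $\varphi$ of orders two, one and zero. ∎

## 6. Proof of Theorem 1

### Step 1. Velocity gauge

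Put $\kappa_i=q_i/(2m_i)$ and $\bar\kappa=\sum q_i/\sum2m_i$. Define $\iota:\mathbb R^3\to\mathcal X$ by $(\iota a)_i=(\kappa_i-\bar\kappa)a$. Then $a\cdot\sum q_ix_i=\langle\iota a,x\rangle$.

Let $u(t)=\int_0^t\mathbf E$ and $\psi=e^{i\langle\iota u(t),x\rangle}\varphi$. Equation (1) becomes
$$i\dot\varphi=(H+u\cdot B+|\iota u|^2)\varphi,\qquad c\cdot B=2\langle\iota c,-i\nabla\rangle .\tag{6}$$
This defines the solutions of (1). For $u\in C_c^\infty((0,T))$ and $\mathbf E=u'$, the propagator of (1) at time $T$ equals that of $H+u\cdot B$, up to a phase.

The operator $H$ is self-adjoint on $W^{2,2}$ and bounded below, and $B(H+C)^{-1/2}$ is bounded for large $C$. The essential spectrum in each sector is a half-line, by the HVZ theorem with symmetry [11, §XIII.5]. It remains to verify (a) and (b) on $\mathcal H_\tau$.

### Step 2. Hypothesis (a)

Let $\rho=\sum_{i<j}|x_i-x_j|^{-1}$. The Kato–Yajima estimate [18] in $\mathbb R^3$ reads $\||x|^{-1}e^{it\Delta}\psi\|_{L^2_tL^2_x}\le C\|\psi\|$. Applied to each pair, it gives $\|\rho\,e^{it\Delta}\psi\|_{L^2_tL^2_x}\le C\|\psi\|$ on $\mathcal X$.

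For $\psi\in W^{2,2}$, the quantity $n(s)=\|\rho\,e^{-itH}\psi\|_{L^2([0,s];L^2)}$ is finite by Hardy's inequality. Since $|\mathcal V|\le C\rho$, Duhamel's formula gives $n(s)\le C\|\psi\|+C\sqrt s\,n(s)$. Taking $s$ small and iterating,
$$\int_0^1\|\rho\,e^{-itH}\psi\|^2dt\le C\|\psi\|^2 .\tag{7}$$
By Duhamel's formula again, (7) implies condition (ii) of Lemma 13.

Fix $c\ne0$ and a scalar band-limited $f$. Integration by parts gives, as forms on $\mathcal D$,
$$B(f'c)=2\int f(t)\,e^{itH}(\partial_{\iota c}\mathcal V)e^{-itH}dt .$$
The commutator identity used here holds on $C_c^\infty$ and extends to $W^{2,2}$ by Hardy's inequality. Since $|\partial_{\iota c}\mathcal V|\le C\rho^2$, estimate (7), summed over unit time intervals, shows that $B(f'c)$ is bounded.

If $B(f'c)$ were scalar on $\mathcal H_\tau$ for every $f$, letting $f\to\delta_0$ would make $\partial_{\iota c}\mathcal V$ constant. But this function is unbounded near a collision of two opposite charges. So (a) holds.

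### Step 3. The field generates compactly supported potentials

Work on $L^2(\mathcal X)$. Let $\mathcal G$ be the closed group generated by the $e^{it(H+c\cdot B)}$. Let $\mathcal F$ be as in Lemma 14, and put $\mathcal A=\mathcal F\cap C_c^\infty(\mathcal X)$. All these functions are $\Gamma$-invariant, because $\mathcal G$ commutes with $\Gamma$.

Let $\mathsf E$ be the set of pairs $e=\{i,j\}$ with $\kappa_i\ne\kappa_j$. It is the edge set of a connected graph on $\{1,\dots,N\}$. Put
$$y_e(x)=\frac{x_i-x_j}{\kappa_i-\kappa_j},\qquad c_e=\frac{q_iq_j}{|\kappa_i-\kappa_j|}\ne0 .$$
The linear map $Y=(y_e)_{e\in\mathsf E}$ is injective, and $y_e(x+\iota a)=y_e(x)+a$.

Since $H/s+c\cdot B\to c\cdot B$ on a core as $s\to\infty$, the group $\mathcal G$ contains the translations by $\iota a$. Apply Trotter's formula to a translate of $H$ and to $-H$. Their sum is multiplication by the $L^2_{\rm loc}$ function
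$$D_a(x)=\mathcal V(x-\iota a)-\mathcal V(x)=\sum_ec_e\Big(\frac1{|y_e-a|}-\frac1{|y_e|}\Big),$$
which is essentially self-adjoint on $W^{2,2}$. So $D_a\in\mathcal F$.

The map $a\mapsto D_a$ is continuous into $L^1_{\rm loc}$. Integrate it against $-\Delta f(a)/4\pi$, using Riemann sums. This gives
$$\sum_ec_ef(y_e)\in\mathcal F\qquad\text{for all real }f\in C_c^\infty(\mathbb R^3).\tag{8}$$

Let $\pi(x)$ be the unordered list of the points $y_e(x)$. Let $\mathcal X'$ be the set, of full measure, on which these points are distinct.

*Claim. For $x^0\in\mathcal X'$ and every neighbourhood $\mathcal O$ of $\pi(x^0)$, there is $G\in\mathcal A$ supported in $\pi^{-1}(\mathcal O)$ with $G(x^0)\ne0$.*

Order the edges $e_1,\dots,e_L$ so that each one after the first meets an earlier one. Choose small disjoint balls $O_k$ centred at $y_{e_k}(x^0)$. Choose $f_k\in C_c^\infty(O_k)$ equal to $e^{\xi_k\cdot y}$ near the centre, where $\xi_k\in\mathbb R^3$. Let $F_k$ be the corresponding function (8), and define
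$$G_1=F_1,\qquad G_k=\langle\nabla G_{k-1},\nabla F_k\rangle .$$
By Lemma 14, $G_L\in\mathcal F$. On its support, each of the $L$ balls contains one of the $L$ points $y_e(x)$, hence exactly one. So the support is compact, and it lies in $\pi^{-1}(\mathcal O)$ if the balls are small.

Near $x^0$ we have $F_k=c_{e_k}e^{h_k}$ with $h_k=\xi_k\cdot y_{e_k}$. Therefore
$$G_L(x^0)=\prod_kc_{e_k}e^{h_k(x^0)}\ \prod_{k\ge2}\Big\langle\nabla h_k,\sum_{l<k}\nabla h_l\Big\rangle .$$
Each $\langle\nabla h_k,\nabla h_l\rangle$ is a constant multiple of $\xi_k\cdot\xi_l$, and the constant is nonzero if $e_k$ meets $e_l$. So each factor in the last product is a nonzero polynomial in $\xi$. A generic $\xi$ proves the claim.

### Step 4. Permutations are the only symmetries

Let $M$ be a bounded operator commuting with $\mathcal A$ and all $e^{itH}$. For open $\mathcal O$, the claim shows that $\pi^{-1}(\mathcal O)$ is, up to a null set, a countable union of sets $\{G\ne0\}$ with $G\in\mathcal A$. So $M$ commutes with all bounded Borel functions of $\pi$.

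Let $\Gamma_0$ be the finite group of linear maps of $\mathcal X$ that permute the functions $y_e$. For a permutation $\varrho$ of $\mathsf E$, the set $\{x:(y_{\varrho e}(x))_e\in\operatorname{Ran}Y\}$ is a subspace. Either it is a null set, or $\varrho$ is induced by an element of $\Gamma_0$. So outside a null set the fibres of $\pi$ are the $\Gamma_0$-orbits, and $M$ commutes with all bounded $\Gamma_0$-invariant functions.

Elements of $\Gamma_0$ act in the same way on the three Cartesian components. The fixed space of any $\gamma\neq1$ thus has codimension at least three, so the set $\Omega$ of Lemma 15 is connected. By that lemma, $M$ is a linear combination of the maps $\psi\mapsto\psi\circ\gamma$, where $\gamma\in\Gamma_0$ is orthogonal and preserves $\mathcal V$. We show that every such $\gamma$ lies in $\Gamma$.

If $N=2$, then $\Gamma_0$ is trivial. Let $N\ge3$. Since $\gamma$ preserves $\mathcal V$, it permutes the collision planes. So it permutes the forms $x_i-x_j$ up to scalars, and thereby permutes the pairs $\{i,j\}$.

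Three of these forms are linearly dependent exactly when their pairs form a triangle. Two pairs meet exactly when they lie in a common triangle. The stars $\{\{i,j\}:j\ne i\}$ are precisely the maximal triangle-free families of pairwise meeting pairs. So stars are mapped to stars, and there is a permutation $\sigma$ with
$$(x_i-x_j)\circ\gamma=\lambda_{ij}(x_{\sigma i}-x_{\sigma j}).$$
The relations around triangles force all $\lambda_{ij}$ to equal one number $\lambda$. Since $\gamma$ has finite order, $\lambda=\pm1$.

Orthogonality gives $m_i^{-1}+m_j^{-1}=m_{\sigma i}^{-1}+m_{\sigma j}^{-1}$ for all $i\ne j$. Hence $m_{\sigma i}=m_i$, and $\sigma\in\Gamma$ by our assumption on the particles. Finally, $y_e\circ\gamma=\lambda y_{\sigma e}$ must be one of the $y_{e'}$, so $\lambda=1$. Thus $\gamma\in\Gamma$.

In the decomposition $L^2(\mathcal X)\cong\bigoplus_\tau\mathcal H_\tau\otimes V_\tau^*$, the group $\Gamma$ acts only on the second factors. So $\{e^{itH}\}\cup\mathcal A$ is irreducible on each $\mathcal H_\tau$. Lemma 13 and Proposition 12 give (b), and Theorem 4 gives Theorem 1. ∎

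## 7. Proof of Theorem 3

Assume (2) is irreducible, and take $B=-\mu$. Then $\mu$ is not constant, and (a) holds because $B(f)\to-\mu$ strongly as $f\to\delta_0$. Lemma 13 applies: case (i) under assumption (A), and case (ii) for bounded $V$. Proposition 12 gives (b), and Theorem 4 gives part (i).

For (ii), irreducibility is clearly necessary. Conversely, let $H_r=H-r\mu$. Since $\mu$ is relatively compact, $\sigma_{\rm ess}(H_r)=[0,\infty)$. Hypothesis (a) holds for $H_r$ as before, and (b) does not depend on $r$. By Theorem 4, controls $r+u(t)$ approximately connect any two finite orthonormal families of equal size in $\operatorname{Ran}1_{(-\infty,0)}(H_r)$.

As $r\to\infty$, we have $H_r/r\to-\mu$ on $D(H)$. So $h(H_r/r)\to h(-\mu)$ strongly for every continuous $h$ with $0\le h\le1_{(-\infty,0)}$. Since $\mu>0$ almost everywhere, it follows that $1_{(-\infty,0)}(H_r)\to1$ strongly. For large $r$, any given finite orthonormal family in $L^2$ is therefore close to one made of bound states of $H_r$.

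Finally, $\mu$ is bounded, so the propagator depends continuously on the control in $L^1$. We may therefore switch the control on and off smoothly. ∎

**Example.** Let $\mu=\exp(-\sum_ka_kx_k^2)$ with distinct $a_k>0$. Let $V$ be bounded, real-analytic and vanishing at infinity, and suppose no nontrivial change of signs of the coordinates preserves $V$. Then (2) is irreducible, hence globally approximately controllable.

To see this, let $M$ commute with $\mu$ and $e^{itH}$, and apply Lemma 14 to the group of unitaries commuting with $M$. Starting from $\sum a_kx_k^2\in\mathcal F$, we get $\sum a_k^jx_k^2\in\mathcal F$ for all $j\ge1$. Hence each $x_k^2\in\mathcal F$. By Lemma 15, $M$ is multiplication by a function constant on each orthant. Since $M$ preserves $W^{2,2}$, it is scalar.

One may take $V=e^{-|x-x^0|^2}$ with all coordinates of $x^0$ nonzero. This drift has no bound state at all.

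## 8. Proof of Proposition 2

For $N=2$, we have $H=-\Delta+V$ on $\mathbb R^3$ with $V=-Z/|x|$. Start the clock at a large time $t_0$. A time-dependent translation and a phase turn (6) into the Kramers–Henneberger form
$$i\partial_t\tilde\varphi=\big(-\Delta+V(x+a(t))\big)\tilde\varphi,\qquad\tilde\varphi(t_0)=\psi(t_0).\tag{9}$$
Here $|\psi(t)|$ is a translate of $|\tilde\varphi(t)|$, and only the path $a$ depends on the field.

Fix $g\in C_c^\infty(\mathbb R^3)$ with $\|g\|_2=1$, and let $V_t=-Z(|x|^2+t^{7/4})^{-1/2}$. By scaling,
$$\|V-V_t\|_2\le Ct^{7/16},\qquad|\nabla V_t|\le Ct^{-7/4},\qquad|\nabla^2V_t|\le Ct^{-21/8}.$$
Define an approximate solution with a Dollard-type phase:
$$\chi(t,x)=(2t)^{-3/2}e^{i|x|^2/4t}\,(e^{-i\Phi(t,\cdot)}g)(x/2t),\qquad\Phi(t,y)=\int_{t_0}^tV_s(2sy+a(s))\,ds .$$
Then $|\nabla_y\Phi|\le Ct^{1/4}$ and $|\nabla_y^2\Phi|\le Ct^{3/8}$, uniformly in $a$ and $t_0\ge1$. A direct computation shows that $\chi$ solves (9) up to an error whose $L^2$ norm is at most
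$$\frac{\|\Delta_y(e^{-i\Phi}g)\|_2}{4t^2}+\|V-V_t\|_2\,\|\chi(t)\|_\infty\le Ct^{-3/2}+Ct^{-17/16}.$$

The unit vector $\chi(t_0)$ does not depend on $a$; take it as the initial state. Then $\|\tilde\varphi(t)-\chi(t)\|\le Ct_0^{-1/16}$ for all $t\ge t_0$ and all fields. Choose $\phi_1\in L^1\cap L^2$ with $\|\phi-\phi_1\|<\delta/2$. Then
$$|\langle\phi,\psi(t)\rangle|\le\delta/2+Ct_0^{-1/16}+C\|\phi_1\|_1\,t_0^{-3/2},$$
which is less than $\delta$ for large $t_0$. ∎

## References

1. M. Mirrahimi, *Lyapunov control of a quantum particle in a decaying potential*, Ann. Inst. H. Poincaré C 26 (2009); arXiv:0805.0910.
2. T. Chambrion, P. Mason, M. Sigalotti, U. Boscain, *Controllability of the discrete-spectrum Schrödinger equation driven by an external field*, Ann. Inst. H. Poincaré C 26 (2009).
3. V. Nersesyan, *Global approximate controllability for Schrödinger equation in higher Sobolev norms and applications*, Ann. Inst. H. Poincaré C 27 (2010).
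4. U. Boscain, M. Caponigro, T. Chambrion, M. Sigalotti, *A weak spectral condition for the controllability of the bilinear Schrödinger equation with application to the control of a rotating planar molecule*, Comm. Math. Phys. 311 (2012).
5. U. Boscain, M. Caponigro, M. Sigalotti, *Multi-input Schrödinger equation: controllability, tracking, and application to the quantum angular momentum*, J. Differential Equations 256 (2014).
6. T. Chambrion, *Periodic excitations of bilinear quantum systems*, Automatica 48 (2012); and *Averaging techniques for the control of bilinear quantum systems with mixed spectrum*, seminar, Strasbourg, 2023.
7. K. Beauchard, E. Pozzoli, *Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms*, arXiv:2410.02383.
8. C. Lan, T.-J. Tarn, Q.-S. Chi, J. W. Clark, *Strong analytic controllability for hydrogen control systems*, arXiv:quant-ph/0409146.
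9. M. Keyl, *Quantum control in infinite dimensions and Banach–Lie algebras: pure point spectrum*, arXiv:1812.09211.
10. C. P. Koch et al., *Quantum optimal control in quantum technologies*, arXiv:2205.12110, §2.2.4.
11. M. Reed, B. Simon, *Methods of Modern Mathematical Physics*, vols. I–IV, Academic Press.
12. A. A. Baranov, *Finitary simple Lie algebras*, J. Algebra 219 (1999); A. A. Baranov, H. Strade, *Finitary Lie algebras*, J. Algebra 254 (2002).
13. K. de Leeuw, I. Glicksberg, *Applications of almost periodic compactifications*, Acta Math. 105 (1961).
14. B. Misra, E. C. G. Sudarshan, *The Zeno's paradox in quantum theory*, J. Math. Phys. 18 (1977); D. Burgarth et al., *Exponential rise of dynamical complexity in quantum computing through projections*, Nature Commun. 5 (2014).
15. J.-M. Coron, *Control and Nonlinearity*, AMS, 2007.
16. H. Epstein, V. Glaser, *The role of locality in perturbation theory*, Ann. Inst. H. Poincaré A 19 (1973); O. Steinmann, Helv. Phys. Acta 33 (1960).
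17. A. Duca, V. Nersesyan, *Bilinear control and growth of Sobolev norms for the nonlinear Schrödinger equation*, arXiv:2101.12103.
18. T. Kato, K. Yajima, *Some examples of smooth operators and the associated smoothing effect*, Rev. Math. Phys. 1 (1989).
19. W. Arveson, *An Invitation to C\*-Algebras*, Springer, 1976.
20. P. R. Chernoff, *Note on product formulas for operator semigroups*, J. Funct. Anal. 2 (1968).
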